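\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}_x}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Bombieri--Vinogradov in almost all short intervals]{The Bombieri--Vinogradov theorem in almost all very short intervals, for multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
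Matom\"aki and Radziwi\l\l\ showed that a multiplicative function has its usual mean value in almost all intervals $(x,x+H]$, however slowly $H$ grows. We show that a Bombieri--Vinogradov theorem holds inside almost all of these intervals: apart from the influence of one character, any $1$-bounded multiplicative function is equidistributed among all the reduced residue classes, for almost all moduli up to $H^{1/2-\delta}$. No lower bound for $H$ in terms of $x$ is needed. In particular, Linnik's problem for the signs of the M\"obius function, and for smooth numbers, has exponent at most $2$ for almost all moduli and almost all starting points.
\end{abstract}

\maketitle

\section{Formulating the problem in very short intervals}

The Bombieri--Vinogradov theorem tells us that the M\"obius function, summed up to $x$, cancels in \emph{every} reduced residue class, for almost every modulus $q\le x^{1/2-\delta}$. The Matom\"aki--Radziwi\l\l\ theorem \cite{MR} tells us that it cancels in almost every interval $(x,x+H]$, as soon as $H\to\infty$. Can one have both at once? For an arithmetic function $f$ put
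\[
\Delta(f,x,H;q,a):=\sum_{\substack{x<n\le x+H\\ n\equiv a \pmod q}}f(n)-\frac1{\varphi(q)}\sum_{\substack{x<n\le x+H\\ (n,q)=1}}f(n).
\]
Write $\E$ for the average $\frac1X\int_X^{2X}\cdots\,dx$, and $q\sim Q$ for $Q<q\le 2Q$. The question is whether
\begin{equation}\label{goal}
\E\sum_{q\sim Q}\max_{(a,q)=1}|\Delta(f,x,H;q,a)|=o(H)
\end{equation}
whenever $H\to\infty$, $H\le X$ and $Q\le H^{1/2-\delta}$. The maximum is inside the average, so the worst class is chosen afresh in each interval. The exponent $\frac12$ is what one would deduce from square-root cancellation, in mean square, in all of the character sums involved.

For the primes this question was studied by Koukoulopoulos \cite{Ko}. His asymptotic results rest on zero-density estimates and need $H>X^{1/6+\varepsilon}$. In this paper we answer it for bounded multiplicative functions, in the whole range of $H$. The simplest cases are as follows.

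\begin{corollary}\label{cor:main}
Fix $\delta>0$, and let $16\le H\le X$ and $\frac12\le Q\le H^{1/2-\delta}$. If $f$ is any multiplicative function with $0\le f\le 1$, then
\[
\E\sum_{q\sim Q}\max_{(a,q)=1}|\Delta(f,x,H;q,a)|\ll_\delta H\left(\frac{\log\log H}{\log H}+\frac1{(\log X)^{1/300}}\right).
\]
If $f$ is the M\"obius function or the Liouville function, then the same bound holds for
\[
\E\sum_{q\sim Q}\max_{(a,q)=1}\Bigg|\sum_{\substack{x<n\le x+H\\ n\equiv a\pmod q}}f(n)\Bigg|.
\]
\end{corollary}

\subsection{Allowing for an exceptional character}
One cannot expect \eqref{goal} for all $f$, since a non-principal character of fixed conductor $r$ violates it through the moduli that are divisible by $r$. It turns out that correcting for a single character is always enough. To identify it we use the distance of Granville and Soundararajan \cite{GSo},
\[
\D(f,g)^2:=\sum_{p\le X}\frac{1-\re f(p)\overline{g(p)}}{p}.
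\]
Call a primitive character $\chi$ \emph{exceptional} (for $f$ and $X$) if its conductor is at most $\exp(3(\log X)^{1/100})$ and
\[
\D(f,\chi(n)n^{it})^2<\tfrac1{13}\log\log X\quad\text{for some } |t|\le 2X.
\]
The trivial character counts as primitive. For large $X$ there is at most one exceptional character (Lemma \ref{lem:unique}). Given a set $\Xi$ of primitive characters, let $\Xi_q$ consist of the characters mod $q$ that they induce. Following Granville and Shao \cite{GS}, we put
\[
\Delta_\Xi(f,x,H;q,a):=\sum_{\substack{x<n\le x+H\\ n\equiv a \pmod q}}f(n)-\sum_{\chi\in\Xi_q}\frac{\chi(a)}{\varphi(q)}\sum_{x<n\le x+H}f(n)\overline\chi(n).
\]

\begin{theorem}\label{thm:main}
Let $f$ be a multiplicative function with $|f|\le1$, and let $X$ be sufficiently large. Let $\Xi$ be a set of at most one primitive character, which contains the exceptional character if there is one. If $16\le H\le X$ and $\frac12\le Q\le\frac12H^{1/2}$, then
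\[
\E\sum_{q\sim Q}\max_{(a,q)=1}|\Delta_\Xi(f,x,H;q,a)|\ll H\left(\frac{\log\log H}{\log(H/Q^2)}+\frac1{(\log X)^{1/300}}\right).
\]
The implied constant is absolute.
\end{theorem}

The trivial bound is $O(H)$. So we obtain cancellation for $Q\le H^{1/2}/(\log H)^B$ with any $B\to\infty$, which is almost the shape of the classical range. Corollary \ref{cor:main} will be deduced from this theorem.

\subsection{Linnik's problem from a typical starting point}
How far along the progression $a\pmod q$ must one go to see both signs of the M\"obius or Liouville function? Starting from the origin, this was recently studied by Ford and Radziwi\l\l\ \cite{FR}, and by Matom\"aki and Ter\"av\"ainen \cite{MT}, who reach $q^{2+\varepsilon}$. For almost all moduli we obtain the same exponent from almost every starting point, no matter how large that point is in terms of $q$.

\begin{corollary}\label{cor:linnik}
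Fix $\varepsilon>0$ and $u\ge1$. Let $Q\to\infty$ and $X\ge Q^{2+\varepsilon}$. For all but a proportion $o(1)$ of the pairs $(q,x)$ with $q\sim Q$ and $X\le x\le2X$, the following holds. Every reduced class mod $q$ contains $\gg_u Q^{1+\varepsilon}$ integers $n\in(x,x+Q^{2+\varepsilon}]$ of each of these three kinds: those with $\mu(n)=1$, those with $\mu(n)=-1$, and those with no prime factor exceeding $X^{1/u}$.
\end{corollary}

\subsection{Limitations}
The average over $x$ cannot be removed. Take distinct primes $p_1,\dots,p_H>H$, and $x$ with $p_h\mid x+h$ for each $h$. Let $f$ be completely multiplicative, with $f(p_h)=0$ when $x+h\not\equiv1\pmod 3$, and $f(p)=1$ at all other primes. On $(x,x+H]$ this $f$ is the indicator function of the class $1\pmod3$, so there the sum over $q$ in Corollary \ref{cor:main} is $\gg H$ once $Q$ is large.

Nor should one hope to save an arbitrary power of the logarithm. Already for long sums, Proposition 1.3 of \cite{GS} shows that the values of $f$ at the large primes can restrict the saving to one factor of $\log X$. We have not tried to optimize the exponent $\frac1{300}$. Our method does not reach moduli beyond $H^{1/2}$, and it gives nothing for the primes themselves.

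\subsection{Earlier work, and the method}
For long sums, Bombieri--Vinogradov theorems for general multiplicative functions were proved by Granville and Shao \cite{GS}, developing Green's use \cite{Gr} of Ramar\'e's identity. Their error term is better than ours when $H\asymp X$. For short intervals the closest work is that of Klurman, Mangerel and Ter\"av\"ainen \cite{KMT}, who bound the variance over $a$ and $x$, for individual moduli almost as large as $H$. This gives equidistribution in \emph{almost all} classes, but for $q$ of size $H^{1/2-\delta}$ it allows a bad class in every interval. When $H$ grows sufficiently slowly, the case of the Liouville function also follows from the two-point Chowla conjecture, recently proved in \cite{Op}, by expanding a square.

The argument of \cite{Gr,GS} extracts a small prime factor $p$ from $n$, and uses that the classes $a/p\pmod q$ are different for different $p$. This fails here, because the intervals at $py$ and $p'y$ come with unrelated classes. We therefore combine Ramar\'e's identity with the iteration of \cite{MR}, which was carried over to the characters of one modulus in \cite{KMT}, and we run it over all the characters of the large sieve at once. That one character should account for everything is familiar from \cite{BGS}.

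Two difficulties are particular to \eqref{goal}. First, passing to primitive characters costs a factor $\log Q$, which can be much more than the method of \cite{MR} saves. We show that the weak part of that saving is confined to very few characters, so that it matters only for small conductors. Second, the integers with an atypical factorization can no longer be discarded because they are rare, since they might fill up one class for each modulus. We rule this out by a variance estimate for sieve weights, in the spirit of Friedlander \cite{Fr}.

\subsection*{Notation}
Throughout, $X$ is sufficiently large, $e(\theta)=e^{2\pi i\theta}$, and
\[
\LL=\log X,\qquad \kappa=\tfrac1{300},\qquad W=\exp(\LL^{3\kappa}).
\]
Thus an exceptional character has conductor at most $W^3$. We write $r_\chi$ for the conductor of $\chi$, and a star on a sum restricts it to primitive characters. The number of primes from a set $\cP$ that divide $n$ is $\omega_\cP(n)$.

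\section{Dirichlet polynomial estimates}

For $Q\ge\frac12$ and $T\ge1$, let $\cF=\cF(Q,T)$ be the set of pairs $z=(\chi,t)$ with $\chi$ primitive, $r_\chi\le2Q$ and $|t|\le T$. To integrate over a subset $\mathcal E$ of $\cF$ means to sum over $\chi$ and integrate over $t$, and $\|\cdot\|_{\mathcal E}$ is the resulting $L^2$-norm. A finitely supported sequence $(c_n)$ has the Dirichlet polynomial
\[
C(z)=\sum_n\frac{c_n\overline\chi(n)}{n^{1+it}}.
\]
A set $\cW\subset\cF$ is \emph{well-spaced} if any two of its points with the same character have $|t-t'|\ge1$. Treating even and odd unit intervals separately, we see that
\begin{equation}\label{discretize}
\|C\|_{\mathcal E}^2\le2\sup_{\substack{\cW\subset\mathcal E\\ \text{well-spaced}}}\ \sum_{z\in\cW}|C(z)|^2 .
\end{equation}

We need three standard mean value theorems (see \cite{Ga} and Chapters 7 and 8 of \cite{Mo1}). The hybrid large sieve gives
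\begin{equation}\label{LS}
\|C\|_\cF^2\ll\sum_n(n+Q^2T)\frac{|c_n|^2}{n^2}.
\end{equation}
If $c_n=0$ for $n>N$, and $\cW$ is well-spaced, then its discrete form and the Hal\'asz--Montgomery inequality give
\begin{align}
\sum_{z\in\cW}|C(z)|^2&\ll(N+Q^2T)\log(2N)\sum_n\frac{|c_n|^2}{n^2},\label{DLS}\\
\sum_{z\in\cW}|C(z)|^2&\ll(N+|\cW|QT^{1/2})\log^2(4QT)\sum_n\frac{|c_n|^2}{n^2}.\label{HM}
\end{align}

We also need the Vinogradov--Korobov estimates (see Chapter 9 of \cite{Mo2}, and \cite{Fo}). If $\xi$ is a non-principal character mod $q$, then
\begin{equation}\label{VKbound}
|L(s,\xi)|\ll\log q+(\log(|\im s|+3))^{2/3}\qquad(\re s\ge1).
\end{equation}
The zero-free region, together with Page's theorem, implies that the functions $L(s,\xi)$ of modulus at most $W^6$ have no zeros with
\begin{equation}\label{VKregion}
\re s\ge1-2\LL^{-0.7},\qquad|\im s|\le3X,
\end{equation}
apart from a possible simple real zero $\beta$, which occurs only for the $\xi$ induced by one particular primitive character.

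The next three lemmas are versions of Lemmas 14, 8 and 11 of \cite{MR}.

\begin{lemma}\label{lem:parseval}
If $1\le H\le X$ and $(c_n)$ is finitely supported, then
\[
\E\Big|\sum_{x<n\le x+H}c_n\Big|^2\ll H^2\int_{-\infty}^\infty\Big|\sum_n\frac{c_n}{n^{1+it}}\Big|^2\min\Big(1,\frac X{H|t|}\Big)^2dt .
\]
\end{lemma}

\begin{proof}
Let $\sigma(y,y')=\sum_{y<n\le y'}c_n$. Average the identity $\sigma(x,x+H)=\sigma(x,x+v)-\sigma(x+H,x+v)$ over $2H\le v\le3H$. This shows that the left-hand side is
\[
\ll\frac1H\int_0^{3H/X}\int_X^{3X}|\sigma(y,(1+\theta)y)|^2\,dy\,d\theta .
\]
By Plancherel's theorem, with $s=1+it$,
\[
\int_0^\infty|\sigma(y,(1+\theta)y)|^2\frac{dy}{y^3}=\frac1{2\pi}\int_{-\infty}^{\infty}\Big|\sum_n\frac{c_n}{n^s}\Big|^2\,\Big|\frac{(1+\theta)^s-1}s\Big|^2dt,
\]
and the last factor is $\ll\min(H/X,1/|t|)^2$.
\end{proof}

\begin{lemma}\label{lem:large}
Suppose that $Q^2T\le X$ and $\exp(\LL^{1/5})\le Y\le X$. Let $P(z)$ have $1$-bounded coefficients supported on the primes in $(Y,eY]$. If $|P(z)|\ge1/V$ on a well-spaced set $\cW\subset\cF$, then
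\[
|\cW|\ll\LL\,(ekV^2)^k,\qquad\text{where } k=\lceil\LL/\log Y\rceil.
\]
\end{lemma}

\begin{proof}
The coefficients $c_n$ of $P^k$ are supported on $(Y^k,(eY)^k]$. They satisfy $|c_n|\le k!$ and $\sum|c_n|/n\le(\sum_{Y<p\le eY}1/p)^k\le1$, so that $\sum|c_n|^2/n^2\le k!\,Y^{-k}$. Now apply \eqref{DLS}, noting that $Y^k\ge X$.
\end{proof}

\begin{lemma}\label{lem:primes}
Suppose that $T\le X$ and $\exp(\LL^{0.99})\le Y\le X$. Let $\cW\subset\cF$ be well-spaced, with at most $W$ elements, all of whose characters have conductor at most $W^3$. If $P(z)$ has coefficients $c_p$ supported on the primes in $(Y,eY]$, then
\[
\sum_{z\in\cW}|P(z)|^2\ll\frac1{\log Y}\sum_p\frac{|c_p|^2}p .
\]
\end{lemma}

\begin{proof}
By duality it suffices to show that, for any complex numbers $v_z$,
\begin{equation}\label{dual}
\sum_n\Lambda(n)e^{-n/Y}\Big|\sum_{z\in\cW}v_z\overline\chi(n)n^{-it}\Big|^2\ll Y\sum_{z\in\cW}|v_z|^2.
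\end{equation}
Expand the square. With $\xi=\overline\chi\chi'$ and $\tau=t-t'$, the coefficient of $v_z\overline{v_{z'}}$ is
\[
K(z,z')=\frac1{2\pi i}\int_{(2)}-\frac{L'}L(s+i\tau,\xi)\,\Gamma(s)Y^s\,ds .
\]
Choose $\sigma_0\in[1-\LL^{-0.7},1-\frac12\LL^{-0.7}]$ at distance at least $\frac14\LL^{-0.7}$ from $\beta$, and move the part of the contour with $|\im s+\tau|\le3X$ to $\re s=\sigma_0$. By \eqref{VKregion} we have $L'/L\ll\LL^2$ on the new contour, which therefore contributes $\ll Y\exp(-\LL^{1/4})$. There is a residue only if $\xi$ is principal or has the zero $\beta$, and it is then $\ll Ye^{-|\tau|}$. Given $\chi$, this happens for at most two primitive characters $\chi'$. Hence
\[
\sum_{z'\in\cW}|K(z,z')|\ll Y+WY\exp(-\LL^{1/4})\ll Y
\]
for each $z$, and \eqref{dual} follows.
\end{proof}

\section{The exceptional character}

\begin{lemma}\label{lem:unique}
A multiplicative function $f$ with $|f|\le1$ has at most one exceptional character. If $0\le f\le1$, then no non-trivial character is exceptional.
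\end{lemma}

\begin{proof}
Let $\chi\ne\chi'$ be primitive characters of conductor at most $W^3$, and let $|t|,|t'|\le2X$. Then $\chi\overline{\chi'}$ is non-principal, and so \eqref{VKbound} gives
\begin{equation}\label{repel}
\begin{split}
\D(\chi(n)n^{it},\chi'(n)n^{it'})^2&=\log\LL-\log\big|L\big(1+\tfrac1\LL+i(t'-t),\chi\overline{\chi'}\big)\big|+O(1)\\
&\ge\tfrac13\log\LL-O(1).
\end{split}
\end{equation}
If both characters were exceptional, the triangle inequality for $\D$ would make this less than $\frac4{13}\log\LL$ for some $t,t'$, which is impossible.

Next observe that
\begin{equation}\label{half}
1-\theta\re w\ge\tfrac12(1-\re w)\qquad(0\le\theta\le1,\ |w|\le1).
\end{equation}
So if $0\le f\le1$ and $\chi$ is non-trivial, then by \eqref{repel}
\[
\D(f,\chi(n)n^{it})^2\ge\tfrac12\D(1,\chi(n)n^{it})^2\ge\tfrac16\log\LL-O(1).\qedhere
\]
\end{proof}

The other characters remain harmless when we remove, or damp, any set of primes.

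\begin{lemma}\label{lem:halasz}
Let $\chi$ be a primitive character with $r_\chi\le W^3$ which is not exceptional for $f$. Let $h$ be multiplicative with $|h|\le1$, and with $h(p)=\theta_pf(p)$ for some $\theta_p\in[0,1]$. If $|t|\le X$ and $X^{1/2}\le N\le X/3$, then
\[
\sum_{N<m\le3N}\frac{h(m)\overline\chi(m)}{m^{1+it}}\ll\LL^{-1/27}.
\]
\end{lemma}

\begin{proof}
Hal\'asz's theorem (see Chapter III.4 of \cite{Te}) implies that, for any multiplicative $g$ with $|g|\le1$ and any $X^{1/2}\le y\le X$,
\[
\frac1y\sum_{m\le y}g(m)\ll(1+M)e^{-M}+\LL^{-1/2},\qquad M=\min_{|\tau|\le\LL}\D(g,n^{i\tau})^2 .
\]
For $g(m)=h(m)\overline\chi(m)m^{-it}$ we have $M\ge\frac1{26}\log\LL$, by \eqref{half}. The result follows by partial summation.
\end{proof}

\section{Reduction to two technical results}\label{sec:key}

\subsection{Integers with a typical factorization}
Let $f,X,H,Q$ be as in Theorem \ref{thm:main}, and put
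\[
A_1=(\log H)^{20000},\qquad B_1=\min\big(H^{1/2}/Q,\ \exp(\LL^{1/10})\big),\qquad\eta=\frac{\log A_1}{\log B_1}.
\]
We may assume that $\eta\le\frac12$, since otherwise $\log(H/Q^2)\ll\log\log H$ and the theorem is trivial. Note that $B_1\le H$, and that
\begin{equation}\label{eta}
\eta\ll\frac{\log\log H}{\log(H/Q^2)}+\LL^{-\kappa}.
\end{equation}
For $j\ge2$ define
\[
\log A_j=1000j^2\log B_{j-1},\qquad\log B_j=\frac{j^4}\eta\log A_j ,
\]
and let $J$ be the largest index with $\log B_J\le\LL^{1/2}$. Finally let
\[
A_*=\exp(\LL^{1-2\kappa}),\qquad B_*=\exp(\LL^{1-\kappa}).
\]
For $j\in\{1,\dots,J,*\}$ let $\cP_j$ be the set of primes in $[A_j,B_j]$. These sets are disjoint. We let $\cS$ be the set of integers which have a prime factor in every one of them.

Since $1/\eta\le\log B_1\le\log H$, for $j\ge2$ we have
\[
\log\log B_j\le j(8+6\log j)\log\log H\le7j^2\log\log H,
\]
whereas $\log A_{j-1}\ge1000^{j-2}\log A_1\ge1250j^4\log\log H$. Therefore
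\begin{equation}\label{notfar}
\log A_{j-1}\ge160j^2\log\log B_j\qquad(j\ge2).
\end{equation}
Next, $\log B_J\ge J!$, so that $J=o(\log\LL)$. Also
\[
\LL^{1/2}<\log B_{J+1}=1000(J+1)^6J^4\eta^{-2}\log A_J,
\]
and $\eta^{-2}\le\LL^{1/5}$. Hence
\begin{equation}\label{top}
2^J=\LL^{o(1)}\qquad\text{and}\qquad\log A_J\ge\LL^{1/4}.
\end{equation}

The first technical result says that the integers outside $\cS$ do not gather in any residue class.

\begin{proposition}\label{prop:sift}
We have
\[
\E\sum_{q\sim Q}\max_a\sum_{\substack{x<n\le x+H,\ n\notin\cS\\ n\equiv a\pmod q}}1\ll(\eta+\LL^{-\kappa})H+QH^{1/2}.
\]
\end{proposition}

The second concerns the sums
\[
S_k(x,\chi):=\sum_{\substack{x<n\le x+H\\ n\in\cS,\ (n,k)=1}}f(n)\overline\chi(n).
\]
The large sieve bounds the sum of $|S_k(x,\chi)|^2$, over the primitive $\chi$ with $r_\chi\le2Q$, by $O(H^2)$. We improve on this for most $x$.

\begin{proposition}\label{prop:energy}
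For each $k\ge1$ there is a set $\mathcal X_k$ of at most $W$ primitive characters such that
\begin{equation}\label{energy1}
\sideset{}{^*}\sum_{\substack{r_\chi\le2Q\\ \chi\notin\mathcal X_k}}\E|S_k(x,\chi)|^2\ll\frac{H^2}{(\log H)^4}.
\end{equation}
Moreover
\begin{equation}\label{energy2}
\sideset{}{^*}\sum_{\substack{r_\chi\le\min(2Q,W^3)\\ \chi\notin\Xi}}\E|S_k(x,\chi)|^2\ll\frac{H^2}{(\log H)^4}+\frac{H^2}{\LL^{8\kappa}} .
\end{equation}
Both bounds are uniform in $k$.
\end{proposition}

These propositions are proved in Sections \ref{sec:sift} and \ref{sec:energy}.

\subsection{Assembling the main theorem}

\begin{proof}[Deduction of Theorem \ref{thm:main} from Propositions \ref{prop:sift} and \ref{prop:energy}]
Write $f=f\1_{\cS}+f\1_{\cS^c}$. For $f\1_{\cS^c}$, each of the two terms in $\Delta_\Xi$ is bounded by the maximum in Proposition \ref{prop:sift}. By \eqref{eta}, and since $QH^{1/2}\ll H/\log(H/Q^2)$, this contribution is acceptable.

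For $f\1_\cS$ we use the orthogonality of characters. A character mod $q=dk$ that is induced by a primitive $\chi \pmod d$ equals $\chi(n)\1_{(n,k)=1}$, and $\varphi(q)\ge\varphi(d)\varphi(k)$. Therefore
\[
\E\sum_{q\sim Q}\max_{(a,q)=1}|\Delta_\Xi(f\1_\cS,x,H;q,a)|\le\sum_{k\le2Q}\frac{\Sigma_k}{\varphi(k)},
\]
where
\[
\Sigma_k:=\sideset{}{^*}\sum_{\substack{r_\chi\sim Q/k\\ \chi\notin\Xi}}\frac{\E|S_k(x,\chi)|}{\varphi(r_\chi)}.
\]
We will apply the Cauchy--Schwarz inequality, using that for any $D\geq\frac12$
\[
\sideset{}{^*}\sum_{r_\chi\sim D}\frac1{\varphi(r_\chi)^2}\le\sum_{d\sim D}\frac1{\varphi(d)}\ll1.
\]
If $Q/k>W^2$ then $\varphi(r_\chi)\gg W^{3/2}$, so the characters in $\mathcal X_k$ trivially contribute $\ll HW^{-1/2}$ to $\Sigma_k$. Applying \eqref{energy1} to the others, we get $\Sigma_k\ll H/(\log H)^2$. If $Q/k\le W^2$ then \eqref{energy2} gives $\Sigma_k\ll H/(\log H)^2+H\LL^{-4\kappa}$. In total we have
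\[
\ll\frac H{(\log H)^2}\sum_{k\le2Q}\frac1{\varphi(k)}+\frac H{\LL^{4\kappa}}\sum_{Q/W^2\le k\le2Q}\frac1{\varphi(k)}\ll\frac H{\log H}+\frac H{\LL^\kappa},
\]
as $\log W=\LL^{3\kappa}$. This is also acceptable.
\end{proof}

\section{Sifted integers in the worst residue class}\label{sec:sift}

The primes in $\cP_j$ may be far larger than $H$, so we cannot sieve each interval separately. Instead we construct a sieve majorant whose variance along a short progression has the right order of magnitude. It is important that this variance tends to zero with the density of the sifted set, because $J$ is not bounded in terms of $H$.

\begin{lemma}\label{lem:sift}
Let $\cP$ be the set of primes in $[A,B]$, where $2\le A\le B^{1/2}$, $B\le B_*$ and $\log\log B\le A$. Put $\gamma=\log A/\log B$. If $q\le H\le X$, then
\[
\E\max_a\sum_{\substack{x<n\le x+H,\ \omega_\cP(n)=0\\ n\equiv a\pmod q}}1\ll\frac{\gamma H}{\varphi(q)}+\Big(\frac{\gamma Hq}{\varphi(q)}\Big)^{1/2}.
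\]
\end{lemma}

\begin{proof}
Let $\cP'$ consist of the primes in $\cP$ that do not divide $q$. Write $\omega=\omega_{\cP'}$ and $L=\sum_{p\in\cP'}1/p$, so that $e^{-L}\ll\gamma q/\varphi(q)$. Let $r$ be the least even integer $\ge12L$, and take Brun's weight
\[
\nu(n)=\sum_{d\mid n}\lambda_d,
\]
where $\lambda_d=\mu(d)$ if $d$ is a product of at most $r$ distinct primes from $\cP'$, and $\lambda_d=0$ otherwise. Then $\nu(n)=1$ if $\omega(n)=0$, and $\nu(n)=\binom{\omega(n)-1}r$ if not. In particular $\nu(n)$ is a non-negative integer, it is at most $2^{\omega(n)}$, and it vanishes for $1\le\omega(n)\le r$. Hence
\[
\1_{\omega(n)=0}\le\nu(n)\le\nu(n)^2\le\1_{\omega(n)=0}+2^{-r}8^{\omega(n)}.
\]
The mean values of $\nu$ and $\nu^2$ over a full period are therefore at most $e^{-L}+2^{-r}e^{7L}\le2e^{-L}$.

Now expand $\nu$ in additive characters:
\[
\nu(n)=\sum_m\rho_m\sum_{\substack{b\bmod m\\ (b,m)=1}}e(bn/m),\qquad\rho_m=\sum_{d:\ m\mid d}\frac{\lambda_d}d .
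\]
The two mean values are $\rho_1$ and $\sum_m\varphi(m)\rho_m^2$. If $\rho_m\ne0$, then $(m,q)=1$ and $m\le B^r\le X^{1/2}$. Moreover $m/\varphi(m)\le(1-1/A)^{-r}\ll1$, as $r\ll A$. Thus
\begin{equation}\label{rho}
0\le\rho_1\ll e^{-L}\qquad\text{and}\qquad\sum_mm\rho_m^2\ll e^{-L}.
\end{equation}

Let $K=\lceil H/q\rceil$ and $G(\theta)=\sum_{0\le i<K}e(i\theta)$, and consider
\[
V(n):=\sum_{0\le i<K}\nu(n+iq)-K\rho_1=\sum_{m>1}\rho_m\sum_{\substack{b\bmod m\\ (b,m)=1}}G(bq/m)\,e(bn/m).
\]
If $K'$ is the least non-negative residue of $K$ mod $m$, then
\[
\sum_{b=1}^{m-1}|G(b/m)|^2=K'(m-K')\le Km .
\]
The fractions $b/m$ above are $1/X$-separated. So the dual form of the large sieve and \eqref{rho} give
\[
\sum_{X<n\le3X}|V(n)|^2\ll XK\sum_mm\rho_m^2\ll XKe^{-L}.
\]

The part of any residue class mod $q$ that lies in $(x,x+H]$ is contained in $\{n+iq:0\le i<K\}$, for some $n\in(x,x+q]$. The maximum in the lemma is therefore at most
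\[
K\rho_1+\Big(\sum_{x<n\le x+q}|V(n)|^2\Big)^{1/2}.
\]
On averaging over $x$ this is $\ll Ke^{-L}+(qKe^{-L})^{1/2}$, and the result follows since $qK\le2H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sift}]
Each $\cP_j$ satisfies the hypotheses of Lemma \ref{lem:sift} (using \eqref{notfar} when $2\le j\le J$). We have $\gamma=\eta/j^4$ for $j\le J$, and $\gamma=\LL^{-\kappa}$ for $j=*$. Summing the bound of the lemma over $q\sim Q$ gives $\ll\gamma H+Q(\gamma H)^{1/2}$. Now sum over $j$.
\end{proof}

\section{Improving on the large sieve in almost all intervals}\label{sec:energy}

In this section we prove Proposition \ref{prop:energy}. Fix $k$, let $g(n)=f(n)\1_{(n,k)=1}$, and put
\[
F(z)=\sum_{\substack{X<n\le3X\\ n\in\cS}}\frac{g(n)\overline\chi(n)}{n^{1+it}},\qquad T=\frac{XB_1}H,\qquad\cF=\cF(Q,T).
\]
Then $1\le T\le X$, and the definition of $B_1$ ensures that
\begin{equation}\label{room}
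Q^2T\le X/B_1.
\end{equation}
By \eqref{LS} we have $\|F\|^2_{\cF(Q,2^iT)}\ll2^i$ for each $i\ge0$. Hence Lemma \ref{lem:parseval} shows that, for any set $\mathcal Y$ of primitive characters of conductor at most $2Q$,
\begin{equation}\label{reduce}
\sum_{\chi\in\mathcal Y}\E|S_k(x,\chi)|^2\ll H^2\Big(\|F\|^2_{\mathcal Y\times[-T,T]}+\frac1{B_1^2}\Big).
\end{equation}

\subsection{Factoring with Ramar\'e's identity}
Let $j\in\{1,\dots,J,*\}$ and $1\le U\le A_j$. Let $\cS_j$ be the set of integers with a prime factor in each $\cP_i$, $i\ne j$. For $Y$ an integral power of $e^{1/U}$ with $A_j/e\le Y\le B_j$, define
\[
P_{j,Y}(z)=\sum_{\substack{Y<p\le Ye^{1/U}\\ p\in\cP_j}}\frac{g(p)\overline\chi(p)}{p^{1+it}},\qquad
M_{j,Y}(z)=\sum_{\substack{X/Y<m\le3X/Y\\ m\in\cS_j}}\frac{g(m)\overline\chi(m)}{(1+\omega_{\cP_j}(m))m^{1+it}}.
\]
There are $O(U\log B_j)$ values of $Y$. The following is the analogue of Lemma 12 of \cite{MR}.

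\begin{lemma}\label{lem:ramare}
We have $\big\|F-\sum_YP_{j,Y}M_{j,Y}\big\|_\cF^2\ll1/U$.
\end{lemma}

\begin{proof}
Let $c_n$ be the coefficients of $\sum_YP_{j,Y}M_{j,Y}$. They are supported on $(X,3Xe^{1/U}]$, and $|c_n|\le1$ because $1+\omega_{\cP_j}(n/p)\ge\omega_{\cP_j}(n)$. Suppose that $Xe^{1/U}<n\le3X$, and that $n$ is not divisible by the square of a prime from $\cP_j$. Then each $p\in\cP_j$ dividing $n$ contributes exactly $g(n)\1_{\cS_j}(n)/\omega_{\cP_j}(n)$ to $c_n$, so that $c_n=g(n)\1_\cS(n)$. The difference in the lemma thus has bounded coefficients, supported on $O(X/U+X/A_j)$ integers in $(X,9X]$. The result follows from \eqref{LS} and \eqref{room}.
\end{proof}

\subsection{The points at which a prime polynomial is small}
For $1\le j\le J$ we use this factorization with $U=U_j:=j^2(\log H)^4$, and we put
\[
\alpha_j=\frac1{10}-\frac1{20j},\qquad\text{so that}\quad\alpha_j-\alpha_{j-1}\ge\frac1{20j^2}.
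\]
Let $\cT_j$ be the set of $z\in\cF$ for which $j$ is the least index such that
\[
|P_{j,Y}(z)|\le Y^{-\alpha_j}\quad\text{for all } Y.
\]
Let $\cU$ be the rest of $\cF$. By Lemma \ref{lem:ramare},
\begin{equation}\label{Tj}
\|F\|_{\cT_j}^2\ll(U_j\log B_j)^2\max_Y\|P_{j,Y}M_{j,Y}\|_{\cT_j}^2+\frac1{U_j}.
\end{equation}

When $j=1$ we have $X/Y\ge Q^2T$ by \eqref{room}, so $\|M_{1,Y}\|_\cF\ll1$ by \eqref{LS}. The first term in \eqref{Tj} is then $\ll(\log H)^{10}A_1^{-1/10}\ll(\log H)^{-4}$.

Now let $j\ge2$ and fix $Y$. At each point of $\cT_j$ there is some $Z$ for which $|P_{j-1,Z}(z)|>Z^{-\alpha_{j-1}}$. We use a power of this polynomial to lengthen $M_{j,Y}$. With $\ell=\ell(Z)=\lceil\log Y/\log Z\rceil$ we have $Y\le Z^\ell\le YZ$, and so
\begin{equation}\label{amplify}
\|P_{j,Y}M_{j,Y}\|_{\cT_j}^2\le\sum_ZY^{-2\alpha_j}(YZ)^{2\alpha_{j-1}}\|P_{j-1,Z}^\ell M_{j,Y}\|_\cF^2 .
\end{equation}
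The last polynomial is supported on $(N,3e^\ell N]$, where $N=XZ^\ell/Y\ge X$. Its $n$th coefficient is at most $\ell!\,\tau_Z(n)$ in absolute value, where $\tau_Z(n)$ counts the divisors of $n$ that are composed of primes from $(Z,eZ]$. For every $y$,
\[
\sum_{n\le y}\tau_Z(n)^2\le y\prod_{Z<p\le eZ}\Big(1+\frac3p+\frac5{p^2}+\cdots\Big)\ll y.
\]
So \eqref{LS} gives $\|P_{j-1,Z}^\ell M_{j,Y}\|_\cF^2\ll(\ell+2)\,\ell!^2\ll\ell^{2\ell}$. Since $\ell\le4\log Y/\log A_{j-1}\le\log B_j$, we deduce from \eqref{notfar} that
\[
\ell^{2\ell}\le\exp\Big(\frac{8\log Y\log\log B_j}{\log A_{j-1}}\Big)\le Y^{1/(20j^2)}.
\]
Each term on the right of \eqref{amplify} is therefore
\[
\ll Y^{-1/(20j^2)}B_{j-1}^{1/5}\ll B_{j-1}^{-49},
\]
by the definition of $A_j$. Now $(\log H)^4$, $j$ and $\log B_{j-1}$ are all at most $B_{j-1}$, and $\log B_j\ll j^6(\log B_{j-1})^2$. So there are $O(B_{j-1}^4)$ values of $Z$, and $U_j\log B_j\ll B_{j-1}^{11}$. The first term in \eqref{Tj} is thus $\ll1/B_{j-1}$. Summing over $j$, we conclude that
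\begin{equation}\label{step1}
\|F\|_{\cF\setminus\cU}^2\ll(\log H)^{-4}.
\end{equation}

\subsection{Reducing to a few characters}
At each point of $\cU$ we have $|P_{J,Y}(z)|>Y^{-1/10}$ for one of $\LL^{O(1)}$ values of $Y$. By \eqref{top} these satisfy $\LL^{1/4}-1\le\log Y\le\LL^{1/2}$. So Lemma \ref{lem:large}, with $V=Y^{1/10}$, shows that any well-spaced subset of $\cU$ has at most $X^{1/5+o(1)}$ elements.

We now factor $F$ using $j=*$ and $U=\LL^4$. Since $QT^{1/2}\le X^{1/2}$ and $Y=X^{o(1)}$, it follows from \eqref{discretize} and \eqref{HM} that $\|M_{*,Y}\|_\cU\ll\LL$. Let
\[
\cV=\{z\in\cU:\ |P_{*,Y}(z)|>\LL^{-10}\ \text{for some } Y\}.
\]
There are $O(\LL^5)$ values of $Y$, so Lemma \ref{lem:ramare} gives
\[
\|F\|_{\cU\setminus\cV}\ll\LL^5\cdot\LL^{-10}\cdot\LL+\LL^{-2}\ll\LL^{-2}.
\]
Together with \eqref{step1} this yields
\begin{equation}\label{step2}
\|F\|_{\cF\setminus\cV}^2\ll(\log H)^{-4}.
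\end{equation}

By Lemma \ref{lem:large} with $V=\LL^{10}$, any well-spaced subset of $\cV$ has at most
\begin{equation}\label{few}
\exp(O(\LL^{2\kappa}\log\LL))\le W
\end{equation}
elements. In particular at most $W$ characters occur in $\cV$. We take $\mathcal X_k$ to be the set of these characters, and \eqref{energy1} follows from \eqref{reduce} and \eqref{step2}.

\subsection{The characters of small conductor}
Let $\cV_0$ be the set of $(\chi,t)\in\cV$ with $r_\chi\le W^3$ and $\chi\notin\Xi$. By \eqref{reduce} and \eqref{step2}, to prove \eqref{energy2} it remains to show that
\begin{equation}\label{step3}
\|F\|_{\cV_0}\ll\LL^{-4\kappa}.
\end{equation}
We factor $F$ once more using $j=*$, this time with the smaller value $U=\LL^{8\kappa}$. The weight in $M_{*,Y}$ can be written as
\[
\frac{\1_{\cS_*}(m)}{1+\omega_{\cP_*}(m)}=\sum_{I\subset\{1,\dots,J\}}(-1)^{|I|}\int_0^1\theta^{\omega_{\cP_*}(m)}\prod_{i\in I}\1_{\omega_{\cP_i}(m)=0}\ d\theta .
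\]
Each integrand, multiplied by $g(m)$, is a function $h$ of the kind allowed in Lemma \ref{lem:halasz}. So on $\cV_0$ we have, by \eqref{top},
\[
|M_{*,Y}(z)|\ll2^J\LL^{-1/27}\ll\LL^{-10\kappa}.
\]
On the other hand, \eqref{discretize}, \eqref{few} and Lemma \ref{lem:primes} give
\[
\sum_Y\|P_{*,Y}\|_{\cV_0}^2\ll\frac1{\log A_*}\sum_{p\in\cP_*}\frac1p\ll\LL^{-1+2\kappa}\log\LL .
\]
There are $O(\LL^{1+7\kappa})$ values of $Y$, so $\sum_Y\|P_{*,Y}\|_{\cV_0}\ll\LL^{5\kappa}$ by the Cauchy--Schwarz inequality. Lemma \ref{lem:ramare} now gives
\[
\|F\|_{\cV_0}\ll\LL^{5\kappa}\LL^{-10\kappa}+\LL^{-4\kappa},
\]
which is \eqref{step3}. This completes the proof of Proposition \ref{prop:energy}, and with it that of Theorem \ref{thm:main}.\qed

\section{Deduction of the corollaries}

\begin{proof}[Deduction of Corollary \ref{cor:main}]
We may suppose that $H$ is large in terms of $\delta$, so that Theorem \ref{thm:main} applies with $\log(H/Q^2)\ge2\delta\log H$. If $0\le f\le1$, then by Lemma \ref{lem:unique} we may take $\Xi$ to consist of the trivial character, and then $\Delta_\Xi=\Delta$.

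Now suppose that $f(p)=-1$ for all $p$. The Vinogradov--Korobov zero-free region and Siegel's theorem imply that
\[
\D(f,\chi(n)n^{it})^2\ge(\tfrac13-o(1))\log\LL\qquad(r_\chi\le\LL,\ |t|\le2X);
\]
see (1.12) of \cite{MRT}. So either we may take $\Xi$ to be empty, or the exceptional character has conductor $r>\LL$. In the second case the terms subtracted in $\Delta_\Xi$ add up to
\[
\ll\sum_{\substack{q\sim Q,\ r\mid q}}\frac Hq\ll\frac H\LL ,
\]
and so they may be dropped.
\end{proof}

\begin{proof}[Deduction of Corollary \ref{cor:linnik}]
Let $H=Q^{2+\varepsilon}$, and let $f$ be either $\mu^2$ or the indicator function of the $X^{1/u}$-smooth numbers. Uniformly for $q\le X^{1/2}$ we have
\[
\sum_{\substack{X<n\le2X\\ (n,q)=1}}f(n)\gg_u\frac{\varphi(q)}qX .
\]
This is elementary for $\mu^2$, and follows from Th\'eor\`eme 1 of \cite{FT} for the smooth numbers. Theorem 1 of \cite{MR} implies that, uniformly for multiplicative functions with values in $[-1,1]$, the mean over $(x,x+H]$ differs by $o(1)$ from the mean over $(X,2X]$ for almost all $x$. We apply this to $f(n)\1_{(n,q)=1}$. Since $q/\varphi(q)$ is bounded on average, it follows that
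\[
\frac1{\varphi(q)}\sum_{\substack{x<n\le x+H\\ (n,q)=1}}f(n)\gg_u\frac Hq
\]
for almost all pairs $(q,x)$.

By Corollary \ref{cor:main} and Markov's inequality, almost all pairs also have the following property: for every $(a,q)=1$, both $\Delta(f,x,H;q,a)$ and the sum of $\mu(n)$ over $n\equiv a\pmod q$ in $(x,x+H]$ are $o(H/q)$. For such pairs every reduced class contains $\gg_uH/q$ smooth numbers from the interval. It also contains $\gg H/q$ squarefree numbers, asymptotically half of which have each sign.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGS} A. Balog, A. Granville and K. Soundararajan, \emph{Multiplicative functions in arithmetic progressions}, Ann. Math. Qu\'e. \textbf{37} (2013), 3--30.

\bibitem{Fo} K. Ford, \emph{Vinogradov's integral and bounds for the Riemann zeta function}, Proc. London Math. Soc. \textbf{85} (2002), 565--633.

\bibitem{FR} K. Ford and M. Radziwi\l\l, \emph{Sign changes of the Liouville function in arithmetic progressions}, arXiv:2605.03349.

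\bibitem{FT} \'E. Fouvry and G. Tenenbaum, \emph{Entiers sans grand facteur premier en progressions arithm\'etiques}, Proc. London Math. Soc. \textbf{63} (1991), 449--494.

\bibitem{Fr} J. B. Friedlander, \emph{Sifting short intervals}, Math. Proc. Cambridge Philos. Soc. \textbf{91} (1982), 9--15.

\bibitem{Ga} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{GS} A. Granville and X. Shao, \emph{Bombieri--Vinogradov for multiplicative functions, and beyond the $x^{1/2}$-barrier}, Adv. Math. \textbf{350} (2019), 304--358.

\bibitem{GSo} A. Granville and K. Soundararajan, \emph{Large character sums: pretentious characters and the P\'olya--Vinogradov theorem}, J. Amer. Math. Soc. \textbf{20} (2007), 357--384.

\bibitem{Gr} B. Green, \emph{A note on multiplicative functions on progressions to large moduli}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{148} (2018), 63--77.

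\bibitem{KMT} O. Klurman, A. P. Mangerel and J. Ter\"av\"ainen, \emph{Multiplicative functions in short arithmetic progressions}, Proc. London Math. Soc. \textbf{127} (2023), 366--446.

\bibitem{Ko} D. Koukoulopoulos, \emph{Primes in short arithmetic progressions}, Int. J. Number Theory \textbf{11} (2015), 1499--1521.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. \textbf{183} (2016), 1015--1056.

\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory \textbf{9} (2015), 2167--2196.

\bibitem{MT} K. Matom\"aki and J. Ter\"av\"ainen, \emph{Linnik's problem for multiplicative functions}, arXiv:2605.27833.

\bibitem{Mo1} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem{Mo2} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS 84, Amer. Math. Soc., 1994.

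\bibitem{Op} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{Te} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, third edition, Amer. Math. Soc., 2015.

\end{thebibliography}

\end{document}
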